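# Vogan Duality for Nonlinear Double Covers

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose $G$ is a simple, simply connected complex group, and $\widetilde G(\mathbb R)$ is the nonlinear double cover of a real form of $G$. To each block of genuine representations with regular infinitesimal character we attach a block of a second real group, in general also nonlinear. The main result is that the first block is equivalent to the category of nilpotent modules over the Ext algebra of the intersection cohomology sheaves in the second. As an application we prove Vogan's character duality for all of these groups.

## 1. Introduction

Suppose $G(\mathbb R)$ is a linear reductive group. Vogan [V] attaches to each block of its representations a block of another group, so that the composition series of standard modules in the first give the character formulas in the second. Summed over strong real forms, which are classes in Galois or $\theta$ cohomology [A2], this is the refined local Langlands correspondence of [ABV]. Soergel [S3] conjectured that the duality comes from an equivalence of categories. Bezrukavnikov and Vilonen [BV] proved this for quasisplit groups at regular integral infinitesimal character; see also [IY].

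For nonlinear groups only the character duality has been studied. It is known for metaplectic groups (Renard and Trapa [RT]), for simply laced groups (Adams and Trapa [AT]), and for spin groups of type $B$ and even rank at certain half-integral infinitesimal characters (Crofts [C]). We prove both the categorical and the numerical statement, in every type.

Let $G$ be simple and simply connected, and let $\widetilde G(\mathbb R)$ be the nontrivial double cover of a real form. Call a root *metaplectic* if it is long, or if $G=G_2$. Set $n_\alpha=2$ if $\alpha$ is metaplectic and $n_\alpha=1$ otherwise. For an infinitesimal character $\lambda$ define
$$
\Delta=\{\alpha\mid n_\alpha\langle\lambda,\alpha^\vee\rangle\in\mathbb Z\},\qquad
\Delta_0=\{\alpha\mid \langle\lambda,\alpha^\vee\rangle\in\mathbb Z\}.
$$

**Theorem 1.1.** *Suppose $\mathcal M$ is a block of genuine Harish-Chandra modules for $\widetilde G(\mathbb R)$, of finite length and with regular generalized infinitesimal character $\lambda$. There is a real reductive group $\widetilde H(\mathbb R)$ with root system $\Delta$, and a block $\mathcal M^\vee$ of its representations with integral root system $\Delta_0$, such that*
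$$
\mathcal M\simeq\{\text{finite dimensional nilpotent right modules over }\operatorname{Ext}^\bullet_{K_H}(\mathcal I,\mathcal I)\}.
$$
*Here $K_H$ is the complexified maximal compact subgroup of $\widetilde H(\mathbb R)$, and $\mathcal I$ is the sum of the twisted intersection cohomology sheaves attached to the irreducible modules in $\mathcal M^\vee$. The equivalence takes wall crossing functors to convolution functors.*

Write $I(z)$ and $L(z)$ for the standard and irreducible modules with parameter $z$.

**Theorem 1.2.** *There is a bijection $z\mapsto z^\vee$ between the parameters of $\mathcal M$ and $\mathcal M^\vee$ with the following property. If $I(z)=\sum_y m(z,y)L(y)$ in the Grothendieck group, then*
$$
L(y^\vee)=\sum_z(-1)^{\ell(y)-\ell(z)}\,m(z,y)\,I(z^\vee),
$$
*where $\ell(z)$ is the dimension of the orbit of $z^\vee$.*

As far as we know Theorem 1.1 is new even for the metaplectic groups of rank greater than one. Theorem 1.2 is new in type $F_4$, and in type $B$ outside the range of [C]. The group $\widetilde H(\mathbb R)$ is constructed in Section 7. It is in Harish-Chandra's class, and may be disconnected. We do not treat singular infinitesimal character, or covers of degree greater than two.

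The proof shows that both categories are determined by the same few data attached to one family of principal series. Following [S1] and [BV], we recover a category from its translation to a singular infinitesimal character. Two new points arise. First, unless the group is quasisplit the most singular translation is zero, so we use a different singular point (Lemma 2.2). Second, a principal series of a nonlinear group can be reducible because of a root which is not integral. We keep track of this by inducing from all minimal parabolic subgroups at once. The comparison is then made in codimension one, as in [AJS] and [IY]. The resulting algebra resembles those found by Solleveld [So] for $p$-adic groups. In the simply laced case our dual grading is the one in [AT].

## 2. Preliminaries on Double Covers

Let $\theta$ be the Cartan involution, $K=G^\theta$, and $\widetilde K$ its double cover, with kernel $\{\pm1\}$. Normalize the invariant form so that long roots have squared length $2$. If $G$ is not simply laced then $G(\mathbb R)$ is split or is $\operatorname{Spin}(p,q)$.

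For a real root $\alpha$ of a $\theta$-stable Cartan subgroup, let $\tilde m_\alpha\in\widetilde K$ be the rotation by $\pi$ in the corresponding $SO(2)$. We use the following facts; see [A1] and [AT, Section 3].

**(2.1a)** If $\alpha$ is real or noncompact imaginary, the cover is nontrivial on the corresponding $SL(2,\mathbb R)$ if and only if $\alpha$ is metaplectic. For $\alpha$ real, $\tilde m_\alpha^2=-1$ if $\alpha$ is metaplectic. Otherwise $\tilde m_\alpha^2=1$, and $\tilde m_\alpha$ is central in the cover of the Cartan subgroup.

**(2.1b)** Suppose $G\ne G_2$ and $\beta$ is complex. The loop $\beta^\vee+\theta\beta^\vee$ lifts to $\widetilde K$ unless $\beta$ is long and $(\beta,\theta\beta)=\pm1$, in which case it does not.

The second follows from the first by inspecting the subgroup generated by $\beta$ and $\theta\beta$. Every simply connected real semisimple algebraic group has a double cover, possibly trivial, satisfying (2.1).

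Let $\mathfrak h$ be a maximally split Cartan subalgebra, $V=\mathfrak h^*$, and $\mathfrak a\subset V$ the $-1$ eigenspace of $\theta$. Let $\Delta_I$ be the imaginary roots, with a positive system $\Delta_I^+$ and Weyl group $W_I$. Let $\widetilde M\subset\widetilde K$ be the centralizer of the split part of $\mathfrak h$.

A principal series is given by an irreducible genuine representation $\sigma$ of $\widetilde M$ and a weight $\lambda\in V$. Here $\lambda$ is $\Delta_I^+$-dominant and extends the infinitesimal character of $\sigma$. Fix such a pair, with $\lambda$ regular. Then $\Delta_I\subset\Delta_0$ and $\theta\Delta=\Delta$. For a long complex root $\beta$, (2.1b) gives
$$
e^{2\pi i\langle\lambda,\beta^\vee+\theta\beta^\vee\rangle}=(-1)^{(\beta,\theta\beta)}.\tag{2.1c}
$$
For a real root $\alpha\in\Delta$ define
$$
\varepsilon(\alpha)=\begin{cases}(-1)^{2\langle\lambda,\alpha^\vee\rangle}&\alpha\text{ metaplectic},\\ \sigma(\tilde m_\alpha)(-1)^{\langle\lambda,\alpha^\vee\rangle}&\text{otherwise.}\end{cases}
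$$

**Lemma 2.2.** *There is a real, $\theta$-fixed vector $\xi\in V$ which is strictly $\Delta_I^+$-dominant, and no other element of its orbit under the Weyl group of $G$ is strictly $\Delta_I^+$-dominant.*

**Proof.** Choose simple roots compatible with a chamber in $\mathfrak a$. For a simple root $\alpha\notin\Delta_I$ write $-\theta\alpha=w_I\alpha^*$, where $w_I\in W_I$ is the longest element. Let $k_\alpha=-\langle\alpha,\rho_I^\vee\rangle=k_{\alpha^*}$. It is a standard property of Satake diagrams that $k_\alpha\in\mathbb Z$ if $\alpha=\alpha^*$.

Choose $\zeta\perp\Delta_I$ with $(\zeta,\alpha)=0$ if $k_\alpha\in\mathbb Z$, and with $(\zeta,\alpha)=\frac12=-(\zeta,\alpha^*)$ on each remaining pair. Put $\xi=\rho_I^\vee+\zeta$. Then $\theta\xi=\xi$. We can pass from $\alpha$ to $w_I\alpha$ through roots by adding simple imaginary roots. Each step raises the value of $\xi$ by one, so some root in the chain is orthogonal to $\xi$.

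Therefore the roots orthogonal to $\xi$ form a $\theta$-stable system with no imaginary roots, and with the same simple restricted roots as $G$. Its half sum of positive coroots is the vector $h\in\mathfrak a$ equal to $1$ on the simple restricted roots.

Suppose $w\xi$ is strictly $\Delta_I^+$-dominant. We may assume $w$ takes the positive roots orthogonal to $\xi$ to positive roots. On the simple roots of the system orthogonal to $w\xi$ we have $wh=1\le h$, and $wh$ is a nonnegative combination of them. Hence $(h,wh)\ge(h,h)$, so $wh=h$. Then $w\in W_I$ and $w\xi=\xi$. ∎

Let $\Delta_0^+$ be the integral roots positive on $\lambda$, and $(W,S)$ the corresponding Coxeter group. Set
$$
W^+=\{v\in W\mid \Delta_I^+\subset v\Delta_0^+\},\qquad N=\{w\in W\mid w\theta=\theta w,\ w\Delta_I^+=\Delta_I^+\}.
$$
For $v\in W^+$ let $\sigma_v$ be $\sigma$ with its highest weight shifted by $v\lambda-\lambda$. Replacing $(\sigma,\lambda)$ by some $(\sigma_v,v\lambda)$, we assume $\xi$ is dominant for $\Delta_0^+$. Its stabilizer is then $W_J$ with $J\subset S$. By Lemma 2.2, $N\subset W_J$, and $W_J$ is the only coset $vW_J$ contained in $W^+$.

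The restricted roots of $G$ divide $\mathfrak a_{\mathbb R}$ into *chambers* $c$, separated by *walls* $Y$. Let $C(c)$ be the positive system of $\Delta$ consisting of $\Delta_I^+$ and the roots positive on $c$. Let $C(\xi,c)$ be the positive system given by $\xi$ plus a small element of $c$. Define $v_c\in W^+$ and $j_c\in W_J$ by
$$
v_c\Delta_0^+=C(c)\cap\Delta_0,\qquad j_c\Delta_0^+=C(\xi,c)\cap\Delta_0 .
$$
Then $u_c=v_c^{-1}j_c$ is the shortest element of $v_c^{-1}W_J$.

Let $\Phi_Y$ be the set of roots in $\Delta$ orthogonal to $\xi$ and $Y$. Since $-\theta$ acts on the roots orthogonal to $\xi$ by a diagram automorphism, $\Phi_Y$ is empty or of type $A_1$, $A_1\times A_1$ or $A_2$. In type $A_2$, by (2.1c), exactly one of the two positive complex roots is integral and the real root is not. We classify walls as follows.

| Type of $Y$ | $\Phi_Y$ |
|---|---|
| even | $A_1\times A_1$ integral, or $\{\pm\alpha\}$ with $\varepsilon(\alpha)=1$ |
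| odd | $\{\pm\alpha\}$ integral with $\varepsilon(\alpha)=-1$ (so $\alpha$ is short) |
| reducing | $\{\pm\alpha\}$ not integral |
| inert | empty, $A_1\times A_1$ not integral, or $A_2$ |

**Lemma 2.3.** *$N$ acts faithfully on $\mathfrak a$ as a reflection group. Its reflections are those in the even and odd walls.*

**Proof.** Let $\Psi$ be the roots of $G$ orthogonal to $\xi$. Then $N$ is the centralizer of $\theta$ in $W(\Psi\cap\Delta_0)\cap W(\Psi\cap\theta\Delta_0)$. By (2.1c), $\Psi\cap\Delta_0$ is $\theta$-stable except in components of $\Psi$ of type $A$. In type $A$ reflection subgroups are parabolic, and so are their intersections. Therefore $N=W(\Psi\cap\Delta_0\cap\theta\Delta_0)^\theta$. This is the fixed group of a diagram automorphism, so it is the Weyl group of the restricted roots. ∎

Let $N_0\subset N$ be the subgroup generated by the reflections in the even walls.

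## 3. Module Categories for Soergel Bimodules

Let $R$ and $A$ be the completions at $0$ of $\mathbb C[V]$ and $\mathbb C[\mathfrak a]$. Let $\mathfrak m\subset A$ be the maximal ideal, $F$ the fraction field of $A$, and $a_Y\in A$ a linear equation of $Y$. For $v\in W^+$ define $\iota_v:R\to A$ by $\iota_v(f)=f\circ v^{-1}|_{\mathfrak a}$. These maps are distinct.

Let $\mathcal H$ be the category of Soergel bimodules for $W$ over $R$. Write $B_s$ for the generators, $B_{\underline w}$ for the product along a reduced word, and $B^*$ for the adjoint of $B$. We have $K_0(\mathcal H)=\mathbb Z[W]$, with $[B_s]=1+s$. Let $T_w$ be the Rouquier complex, where $T_s=[R\to B_s]$ has $B_s$ in degree $0$.

The bimodule $B_J=R\otimes_{R^J}R$ is an algebra in $\mathcal H$. We have $T_sB_J\simeq B_J$ for $s\in J$, and $T_{w_J}$ is homotopic to a complex in degrees $\le0$ whose last term is $B_J$ [EW].

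We consider categories $\mathcal C$ with a right action of $\mathcal H$, where $\mathcal C$ is the category of finitely generated projective modules over an algebra finite over $R^W$. A *module* means a finitely generated module over this algebra; $\mathcal H$ acts on modules by exact functors. Let $\mathcal C_J$ be the category of summands of the free $B_J$-modules $PB_J$, for $P\in\mathcal C$.

The indecomposable objects of $\mathcal H_J$ are indexed by the cosets $yW_J$ [W]. The underlying bimodule is the indecomposable one attached to the longest element of the coset. If $y$ is shortest in its coset, $B_{\underline y}B_J$ contains this object once, and the other summands belong to smaller cosets. Modulo maps factoring through smaller cosets, its endomorphism ring is $R$, acting on the left.

A module $X$ with an action of $A$ is *free* if every $\operatorname{Hom}(P,X)$, $P\in\mathcal C$, is free over $A$. For $w\in N$, a map $f$ between two modules with $A$-actions is *$w$-linear* if $fa=w(a)f$ for all $a\in A$.

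**Definition 3.1.** Suppose $W'\subset N$ is a subgroup. We say $\mathcal C$ is *of type $W'$* if it is generated under $\mathcal H$ and summands by objects $M_c$, one for each chamber, with actions of $A$ satisfying the following conditions.

- **(P1)** $R$ acts on $M_c$ through $\iota_{v_c}$, and $M_cB_s=0$ if $v_c\alpha_s\in\Delta_I$.
- **(P2)** For $v\in W^+$ the complex $M_cT_{v_c^{-1}v}$ is quasi-isomorphic to a free module $I_{c,v}$.
- **(P3)** $\operatorname{Hom}(M_{c'},I_{c,v})$ has rank one if $v\in W'v_{c'}$, and is zero otherwise.
- **(P4)** For $w\in W'$ there is a $w$-linear isomorphism $M_c\to M_{wc}$.

Put $Q_c=B_{\underline u_c}B_J\in\mathcal H_J$ and $D_c=M_cQ_c\in\mathcal C_J$. Suppose $c$ and $c'$ are adjacent along $Y$.

- **(P5)** If $Y$ is not reducing, $D_c$ and $D_{c'}$ are $A$-linearly isomorphic. If $Y$ is reducing, there are $A$-linear maps in both directions with composition $a_Y$, neither of them divisible by $a_Y$.
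- **(P6)** Suppose the reflection $r$ in $Y$ lies in $N$. Then $Y$ is even if and only if $r\in W'$ and $D_c$ has an $r$-linear involution $\omega$ with $1-\omega$ divisible by $a_Y$.

By (P6), $N_0$ is a normal subgroup of $W'$.

**Theorem 3.2.** *Suppose $W'/N_0$ is cyclic. Any two categories of type $W'$ are equivalent as $\mathcal H$-module categories, by an equivalence taking $M_c$ to $M_c$.*

### 3.1 Reduction to the singular category

In this subsection we use only (P1)–(P3). Let $\mathcal N=\operatorname{sgn}\otimes_{W_I}\mathbb Z[W]$, with orthonormal basis $e_v=1\otimes v$ for $v\in W^+$. The group $N$ acts on the left by isometries commuting with $W$. By Lemma 2.2, $e_v[B_J]=0$ unless $v\in W_J$.

By (P1), the rank of $\operatorname{Hom}(P,M_cB)$ depends only on $e_{v_c}[B]$. So $I_{c,v}B_s=0$ if $vs\notin W^+$. If $vs\in W^+$ then, by (P2) and $T_sB_s\simeq B_s$, the module $I_{c,v}B_s$ is an extension with quotients $I_{c,v}$ and $I_{c,vs}$. Hence for any product $B$ of generators, $I_{c,v}B$ is filtered by modules $I_{c,v'}$, with multiplicities given by $e_v[B]$. In particular
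$$
D_c\simeq I_{c,v}B_J\quad(v\in W_J).\tag{3.3}
$$

The two actions of $A$ on $\operatorname{Hom}(M_{c'},I_{c,v}B)$ agree on the image of $R^W$. So after tensoring with $F$ this is a semisimple bimodule. By (P3) it is the sum of its $w$-linear parts, for $w\in W'$, and
$$
\text{the $w$-linear part has dimension }\langle e_v[B],e_{wv_{c'}}\rangle.\tag{3.4}
$$
By additivity this holds for all $B\in\mathcal H$.

**Lemma 3.5.**

(a) *If $XB_J=0$ then $\operatorname{Hom}(X,I_{c,j_c}/a)=0$ for all $a\in A$.*

(b) *If $XQ=0$ for all $Q\in\mathcal H_J$ then $\operatorname{Hom}(X,P/a)=0$ for all $P\in\mathcal C$ and $a\in R^W$.*

(c) *Suppose $J'\subset J$. A map of $B_{J'}$-modules into $I_{c,j_c}B_{J'}$ is zero modulo $a\in A$ if it becomes so after applying $\otimes_{B_{J'}}B_J$.*

**Proof.** For (a) apply the autoequivalence $T_{w_J}$ of the derived category. The target becomes the module $I_{c,j_cw_J}/a$, and the source lies in negative degrees.

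For (b) we may assume $P=M_c$, by adjunction. Applying $T_{u_c}$ reduces this to (a), since $H^0(XT_{u_c})$ is a quotient of $XB_{\underline u_c}$.

In (c) the image $X$ in $(I_{c,j_c}/a)B_{J'}$ satisfies $XB_J=0$. Apply (a) to the adjoint map $XB_{J'}\to I_{c,j_c}/a$. ∎

Each $P\in\mathcal C$ defines a functor $\mathcal F_P:\mathcal H_J\to\mathcal C_J$ by $\mathcal F_P(Q)=PQ$. The category of such functors is an $\mathcal H$-module category, via $(\mathcal FB)(Q)=\mathcal F(BQ)$.

**Proposition 3.6.** *The functor $\mathcal F_{M_c}$ is determined by $D_c$ and its action of $A$. The functor $P\mapsto\mathcal F_P$ is fully faithful.*

**Proof.** If $yW_J\ne u_cW_J$, the longest element of $yW_J$ has a left descent $s$ with $v_c\alpha_s\in\Delta_I$. So $M_c$ kills the corresponding object of $\mathcal H_J$. Modulo these objects $\mathcal H_J$ is additively generated by $Q_c$, whose endomorphisms all come from $R$. This proves the first statement. It also shows that
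$$
\operatorname{Hom}(\mathcal F_{M_c},\mathcal F_P)\subset\operatorname{Hom}_R(M_cQ_c,PQ_c),
$$
where $R$ acts on $M_c$ and on $P$.

By adjunction it is enough to prove full faithfulness for maps $M_c\to P$, with $P=M_{c'}B$ and $B$ a product of generators. We claim the rank of $\operatorname{Hom}_R(M_cQ_c,PQ_c)$ is at most that of $\operatorname{Hom}(M_c,P)$.

Filtering $P$, we may replace it by $I_{c',v}$. Put $\Theta=B_{\underline u_c}B_JB_{\underline u_c}^*$. The maps in question are the elements of $\operatorname{Hom}(M_c,I_{c',v}\Theta)$ which are $w$-linear for a $w$ with $v=wv_c$. By (3.4) they vanish unless $w\in W'$. In that case their rank is
$$
\langle e_v[\Theta],e_v\rangle=\langle e_{v_c}[\Theta],e_{v_c}\rangle=\langle e_{j_c}[B_J],\,e_{v_c}[B_{\underline u_c}]\rangle=1 .
$$
This proves the claim.

By Lemma 3.5(b) the map $f\mapsto\mathcal F_f$ is injective, so its cokernel is torsion. Suppose $\mathcal F_f=a\eta$, where $a\in R^W$ is nonzero in $A$. The image of $f$ in $P/a$ is killed by $\mathcal H_J$, so it is zero by Lemma 3.5(b). Thus $f=af'$ and $\eta=\mathcal F_{f'}$. ∎

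### 3.2 Proof of Theorem 3.2

By Proposition 3.6 it suffices to identify the full subcategories with objects $D_c$, compatibly with the actions of $A$.

By (3.3) and (3.4), $\operatorname{Hom}(D_{c'},D_c)$ is a free $A$-module, whose $w$-linear part has rank one for each $w\in W'$. Call this part $L(c',c,w)$. It is saturated, so it is free. Generically these parts span.

**Step 1.** The product of two generators of such lines is a multiple of a generator. We claim the divisor of this multiple is the same in both categories. By (P4) we may take $w=1$. Localize at a prime $\mathfrak q$ of height one. By (P5) all the $D_c$ become isomorphic, unless $\mathfrak q=(a_Y)$ with $Y$ reducing. In that case they fall into two classes, one for each side of $Y$, and the generators between the classes have product $a_Y$. This proves the claim.

So the isomorphisms between corresponding lines in the two categories can be multiplied. They form an extension by $A^\times$ of a connected groupoid with vertex group $W'$. Equivalently we have an extension
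$$
1\to A^\times\to\mathcal G\to W'\to1 .
$$
A splitting gives a generic isomorphism of the two categories which matches all the lines.

**Step 2.** We decide when this isomorphism matches the lattices $\operatorname{Hom}(D_{c'},D_c)$. They are free, so we may localize at $\mathfrak q$. The left and right actions of $A$ separate $w$ from $w'$ unless the two act in the same way modulo $\mathfrak q$. So the localized lattice is the sum of its lines, unless $\mathfrak q=(a_Y)$ and the reflection $r$ in $Y$ lies in $W'$.

In that case $Y$ is not reducing, by Lemma 2.3. The lattice is a sum of pieces indexed by the cosets of $\{1,r\}$. By (P4) and (P5), each piece is a translate of
$$
\mathcal E_r=\operatorname{End}(D_c)_{\mathfrak q}\cap(F+F\omega).
$$
Here $c$ is adjacent to $Y$ and $\omega$ is an $r$-linear automorphism of $D_c$. Taking a square root in $A^r$, we may assume $\omega^2=1$.

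Suppose $f=a_Y^{-1}(a+b\omega)\in\mathcal E_r$. The elements $a_Yf\pm fa_Y$ show that $a,b\in A_{\mathfrak q}$. Applying this to $f^2$ gives $a^2\equiv b^2\pmod{\mathfrak q}$. Hence $\mathcal E_r$ is spanned either by $1$ and $\omega$, or by $1$ and $(1\mp\omega)/a_Y$ for exactly one choice of sign. By (P6) the second case occurs precisely when $Y$ is even, and we then choose $\omega$ so that the sign is $-$.

Thus a splitting matches the lattices if and only if it takes $\omega$ to $\omega$ modulo $a_Y$, for every even wall. In any case it takes $\omega$ to $b\omega$ with $b\,r(b)=1$, so $b\equiv\pm1\pmod{a_Y}$. The condition can therefore be tested modulo $\mathfrak m$.

**Step 3.** For each even reflection $r$ we now have a preferred lift $g_r\in\mathcal G/(1+\mathfrak m)$, of order two. It is characterized by matching the local lattices. Since conjugation preserves this property, $gg_rg^{-1}=g_{wrw^{-1}}$ whenever $g$ lies over $w$.

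A finite reflection group is presented by its reflections, subject to these relations. So the $g_r$ generate a normal subgroup mapping isomorphically onto $N_0$. The quotient by it is a central extension of the cyclic group $W'/N_0$ by $\mathbb C^\times$, and so splits. This gives a splitting modulo $1+\mathfrak m$ containing every $g_r$. It lifts to $\mathcal G$ because $1+\mathfrak m$ is uniquely divisible. ∎

## 4. Harish-Chandra Modules

Identify $R$ with the completion of the center $Z(\mathfrak g)$ at $\lambda$. Consider finitely generated genuine $(U(\mathfrak g)\otimes_{Z(\mathfrak g)}R,\widetilde K)$-modules. These are the modules over an algebra finite over $R$, and those of finite length are the Harish-Chandra modules of Theorem 1.1. By [S2], $\mathcal H$ acts by projective functors. The bimodule $B_{J'}$ acts by translation onto and off the corresponding wall, when that wall contains a translate of $\lambda$.

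Let $\mathfrak p_c$ be the minimal parabolic subalgebra attached to $c$. For $v\in W^+$ let $\mathbf V_{c,v}$ be the generalized Verma module for $(\mathfrak g,\widetilde M)$ induced from $\mathfrak p_c$, with parameter $(\sigma_v,v\lambda+t)$. Here $t\in\mathfrak a$ is a formal variable. Let $\Pi$ be the Bernstein functor to $(\mathfrak g,\widetilde K)$-modules [KV], and put
$$
I_{c,v}=\Pi(\mathbf V_{c,v}),\qquad M_c=I_{c,v_c}.
$$
These are deformed principal series.

**Proposition 4.1.** *The $M_c$ are projective. They generate a sum of blocks $\mathcal C$, which satisfies (P1)–(P4) with*
$$
W'=\{w\in N\mid w\sigma\simeq\sigma_w\}.
$$
*Every block occurs in this way for some $(\sigma,\lambda)$.*

**Proof.** For $X$ of finite length, $\operatorname{Hom}(M_c,X)=\operatorname{Hom}(\mathbf V_{c,v_c},\mathcal J_c(X))$. Here $\mathcal J_c(X)$ is the Jacquet module, the space of vectors in the algebraic dual of the contragredient of $X$ which are killed by a power of the nilradical of $\mathfrak p_c$. The functor $\mathcal J_c$ is exact and faithful [Wa, Chapter 4]. The parameter of $\mathbf V_{c,v_c}$ is integrally dominant, so maps out of it form a generalized weight space. Hence $M_c$ is projective.

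Wall crossing kills $\mathbf V_{c,v}$ if $vs\notin W^+$. If $vs\in W^+$ and $v_c^{-1}vs>v_c^{-1}v$, it gives an exact sequence
$$
0\to\mathbf V_{c,v}\to\mathbf V_{c,v}B_s\to\mathbf V_{c,vs}\to0 .
$$
The functor $\Pi$ commutes with projective functors. By the Iwasawa decomposition it is exact on these sequences, and the $\widetilde K$-types of $I_{c,v}$ are free over $A$. This gives (P1) and (P2). Conjugation by a representative of $w$ in $\widetilde K$ gives (P4).

The Jacquet module of a principal series has the character of the sum of the generalized Verma modules whose parameters are conjugate to its own under the restricted Weyl group [HS]. Since $\lambda$ is regular, this gives (P3). It also shows that there are no maps between the objects built from two inequivalent families $\{(\sigma_v,v\lambda)\}$.

Finally, if $X$ is irreducible then $\mathcal J_c(X)\ne0$. So $X$ is a quotient of some $I_{c,v}$, and hence of some $M_cB$, for a suitable family. ∎

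## 5. Sheaves on the Dual Flag Variety

Let $H$ be the product of a torus and a simply connected group, with maximal torus $T$, $\operatorname{Lie}T=V$, and root system $\Delta$. Let $\vartheta$ be an involution of $H$ acting on $V$ by $-\theta$. Let $\widetilde H(\mathbb R)$ be a real group in Harish-Chandra's class with Cartan involution $\vartheta$, which is a double cover on each real simple factor. Write $K_H\to H$ for its complexified maximal compact subgroup, and $T_K$ for the preimage of $T$.

Let $\mathcal L$ be the local system on $T$ with monodromy $e^{2\pi i\langle\lambda,\alpha^\vee\rangle}=\pm1$ along each coroot, trivial on the central torus. A *dual datum* consists of these objects and a local system $\tau$, subject to the following conditions.

- **(D1)** The cover satisfies (2.1), with the same roots metaplectic as for $G$.
- **(D2)** A $\vartheta$-imaginary root $\alpha$ is compact if and only if $\varepsilon(\alpha)=1$.
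- **(D3)** $\tau$ is an irreducible genuine local system on $(K_H\times T)/T_K$, equivariant for $K_H$ and $(T,\mathcal L)$. For each simple root $\alpha\in\Delta_I$, the monodromy of $\tau$ around the poles of the corresponding $\mathbb P^1$ does not have the eigenvalue $1$.

Given a positive system, $\tau$ is the same as an irreducible genuine representation of $T_K$ with differential $(\lambda-\rho)|_{\mathfrak a}$. The monodromies for a $\vartheta$-real simple root $\alpha$ are then
$$
\tau(\tilde m_\alpha)^{\pm1}e^{\pi i\langle\lambda-\rho,\alpha^\vee\rangle}.\tag{5.1}
$$
Let $W'_H$ be the group of $w\in N$ which have a representative in $K_H$ fixing the local system $\tau$.

For a positive system $C$ let $b_C\supset T$ be the corresponding Borel subgroup, with unipotent radical $U_C$. Let $\mathcal D(C)$ be the genuine $K_H\times(T,\mathcal L)$-equivariant derived category of $H/U_C$. If $\lambda$ is $C$-dominant, its perverse sheaves are the genuine Harish-Chandra modules for $\widetilde H(\mathbb R)$ with infinitesimal character $\lambda$ on the derived group [BB]. A *parameter* is an orbit with an irreducible equivariant local system. Thus $\tau$ defines a parameter $(\tau,C)$ on the orbit of $b_C$. We always place local systems in degree $0$.

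There are intertwining functors $\nabla_{C,C'}:\mathcal D(C)\to\mathcal D(C')$, given by $*$-convolution with Schubert cells. We use the following results of Lusztig and Yun [LY]. They are stated over finite fields, and pass to $\mathbb C$ in the usual way.

- If $C\cap\Delta_0=C'\cap\Delta_0$, then $\nabla_{C,C'}$ is an equivalence preserving semisimple complexes. Also $\mathcal D(wC)\simeq\mathcal D(C)$ for $w\in W$. We use these equivalences to identify all the $\mathcal D(C)$ with one category $\mathcal D$.
- $\mathcal H$ acts on the semisimple complexes in $\mathcal D$. If $\beta$ is an integral simple root of $C$, corresponding to $s\in S$, then $B_s$ is pushing forward and pulling back along the $\mathbb P^1$-fibration $\pi_\beta$. The functor $\nabla_{C,s_\beta C}$ is the cone of $1[-2]\to B_s$.

We regard the semisimple complexes, with morphisms $\prod_i\operatorname{Ext}^i$, as the projective modules over the completed Ext algebra. Any $\mathcal K\in\mathcal D$ then defines a module $\operatorname{Hom}^\bullet(-,\mathcal K)$.

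Call a parameter for $C$ *minimal* if its involution takes every complex simple root into $C$, and no real simple root has a monodromy with eigenvalue $1$. By (D1) and (5.1) its real roots are then integral. The parameter $(\tau,C(c))$ is minimal. Let $M_c$ be its intersection cohomology sheaf, with the action of $A=H^\bullet_{T_K}(\mathrm{pt})^\wedge$.

**Lemma 5.2.** *A minimal parameter is clean, and is killed by $\pi_{\beta*}$ for each real simple root $\beta$. Every simple perverse sheaf is a summand of $MB$, for some minimal $M$ and some $B\in\mathcal H$.*

**Proof.** The real roots span the Levi factor of a $\vartheta$-stable parabolic subgroup. The orbit is open in the preimage of a closed orbit on the corresponding partial flag variety. The monodromy condition shows that $\pi_{\beta*}$ kills both $j_!\tau$ and $j_*\tau$, and hence their cone.

Suppose the cone is nonzero, and take a maximal orbit in its support. For some real simple $\beta$ this orbit is not open in its saturation under $\pi_\beta$. The support then meets the relevant fibers in finite sets, so $\pi_{\beta*}$ does not kill the cone. This is a contradiction.

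A parameter which is not minimal is obtained from a smaller orbit by one simple root. The operation is $B_s$, followed by taking a summand, if the root is integral, and an intertwining equivalence if it is not. The second statement follows by induction on dimension. ∎

**Proposition 5.3.** *The $M_c$ generate a direct summand $\mathcal C^\vee$ of the category of semisimple complexes. It satisfies (P1)–(P4) with $W'=W'_H$. The modules $I_{c,v}$ are concentrated in even degrees on the objects $M_{c'}B$, for $B$ a product of generators.*

**Proof.** Suppose $C\supset\Delta_I^+$. Let $M'$ be minimal for $C$, with orbit $\mathcal O'$, and suppose the fixed space of its involution has dimension at least $\dim\mathfrak a$. Let $Z$ be the orbit of $b_C$ under $b_{C(c)}$. By adjunction and cleanness
$$
\operatorname{Hom}^\bullet(M',M_c\nabla_{C(c),C})=\operatorname{Hom}^\bullet_{T_K}(M'|_Z,\tau).
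$$

A cocharacter in $c$ contracts $Z$ to $b_C$, because $C\supset\Delta_I^+$. The closure of $\mathcal O'$ is smooth. Its boundary orbits have larger fixed spaces, so they do not contain $b_C$. Hence $Z\cap\overline{\mathcal O'}$ is empty unless $b_C\in\mathcal O'$. In that case it is an affine space contained in $\mathcal O'$. So the displayed space is free of rank one over $A$, with an even generator, if $M'$ has parameter $(\tau,C)$. Otherwise it is zero.

Write $\mathcal K_{c,v}$ for $M_c\nabla_{C(c),C}$, where $C\cap\Delta_0=v\Delta_0^+$. If $vs\notin W^+$, then $B_s$ can be moved across the intertwining functor to a real simple root of $M_c$. So $\mathcal K_{c,v}B_s=0$. Otherwise $\mathcal K_{c,v}B_s$ is an extension of even shifts of $\mathcal K_{c,v}$ and $\mathcal K_{c,vs}$.

By induction and adjunction, $\operatorname{Hom}^\bullet(M_{c'}B,\mathcal K_{c,v})$ is even and free. So the triangles defining the intertwining functors give short exact sequences of modules. This proves (P2), with $I_{c,v}=\operatorname{Hom}^\bullet(-,\mathcal K_{c,v})$.

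For (P3) put $w=vv_{c'}^{-1}$ and take $C=wC(c')$. Then $M_{c'}$ has parameter $(\tau,C)$ precisely when $w\in W'_H$. The same observation gives (P4), and (P1) follows from Lemma 5.2.

The computation applies to any two minimal parameters, provided we order them by the dimension of the fixed space. By Verdier duality, which preserves minimality, it applies in the other order as well. So a minimal object is either one of the $M_c$ or is orthogonal to all $M_cB$. By Lemma 5.2, $\mathcal C^\vee$ is a direct summand. ∎

## 6. Standard Modules and Wall Crossing

For each positive system $C$ of $\Delta$, both $\mathcal C$ and $\mathcal C^\vee$ have a set of standard objects $S_z$. Each comes with an involution $\theta_z$ of $V$. Let $A_z$ be the completed ring of functions on its $-1$ eigenspace.

For $\mathcal C^\vee$ put $S_z=\operatorname{Hom}^\bullet(-,j_{z*}\tau_z)$, and let $\theta_z$ be the negative of the involution of the orbit.

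For $\mathcal C$, first suppose $C\supset\Delta_0^+$. Extend $C$ to a positive system for $G$, and use it to localize [BB]. A twisted local system $z$ on a $\widetilde K$-orbit deforms over $A_z$. Let $S_z$ be the space of sections of the $!$-extension of this deformation. It is free over $A_z$, and its closed fiber is the standard module $I(z)$, with unique irreducible quotient $L(z)$. The other composition factors of $I(z)$ lie on smaller orbits. The standard objects on the open orbit are the $M_c$. For general $C$ we transport $C$ and $\theta_z$ by $W$.

On both sides, the words real, imaginary and complex now refer to $\theta_z$. For a simple root $\beta$ of $C$, let $T_\beta$ be the corresponding $T_s$ if $\beta$ is integral, and the identity otherwise.

**Lemma 6.1.** *Suppose $z$ is a parameter for $C$ and $\beta$ is simple. Put $C'=s_\beta C$.*

(a) *If $\beta$ is complex and $\theta_z\beta\notin C$, then $S_zT_\beta\simeq S_{z'}$. Here $z'$ is a parameter for $C'$, with $\theta_{z'}=\theta_z$.*

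(b) *If $\beta$ is real there is an exact sequence*
$$
0\to S_{z'}\xrightarrow{\ \phi\ }S_zT_\beta\to\bigoplus S_{z''}\to0 .
$$
*Here $z'$ and the $z''$ are parameters for $C'$, with $\theta_{z'}=\theta_z$ and $\theta_{z''}=s_\beta\theta_z$. The sum is nonempty if $\beta$ is not integral.*

(c) *Every standard object other than the $M_c$ occurs as $S_{z'}$ in (a) or as some $S_{z''}$ in (b).*

*For $\mathcal C^\vee$, (a) and (b) are asserted provided the modules of the same length as $S_z$ which appear are torsion free.*

**Proof.** These are computations on the fibers of $\pi_\beta$.

For $\mathcal C$, the functor $T_\beta$ is the intertwining functor [BG]. It takes the $!$-extension from $\mathbb A^1$ to the delta module at the remaining point, which is (a). It takes the $!$-extension from $\mathbb G_m$ to a $*$-extension. In (b), $\phi$ is the natural map from the $!$-extension to this $*$-extension. Its cokernel is the sum of the deformed delta modules at the poles with trivial monodromy. If $\beta\in\Delta$ is not integral there is such a pole, by (2.1a) and (5.1).

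The same computations for a simple root of $G$ outside $\Delta$ give isomorphisms. Such a root is not imaginary, and if it is real it has no trivial monodromy. So the $S_z$ do not depend on the extension of $C$ to $G$.

For $\mathcal C^\vee$, in (a) the functor takes a point to the $*$-extension from its complement. In (b) it does nothing if $\beta$ is compact for $K_H$. If $\beta$ is noncompact, which includes the nonintegral case, it takes one pole to the $*$-extension from its complement. This gives a triangle
$$
j_{z'*}\tau_{z'}[-2]\to j_{z*}\tau_z\nabla_{C,C'}\to\bigoplus j_{z''*}\tau_{z''},
$$
where $z'$ lies at the other pole. The first map is invertible after inverting $\beta$, and so is the unit $1[-2]\to B_s$ onto a summand. So both are injective on torsion free modules, and the triangles give the asserted exact sequences.

For (c), a parameter which does not arise in this way is on the open orbit in the case of $\mathcal C$, and is minimal in the case of $\mathcal C^\vee$. ∎

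By (a), $I_{c,j_c}$ is standard for $C(\xi,c)$. Suppose we move away from it by (a) and (b), keeping the involution $\theta$. The parameters $z'$ which we meet belong to the same principal series. For $\mathcal C^\vee$ they are the $(\tau,C)$. For $\mathcal C$ this holds because the closed fibers of $S_{z'}$ and $S_zT_\beta$ have the same character, and the character of a principal series does not depend on $c$.

**Proposition 6.2.** *Both $\mathcal C$ and $\mathcal C^\vee$ satisfy (P5) and (P6).*

**Proof.** Suppose $c$ and $c'$ are adjacent along $Y$. The positive systems $C(\xi,c)$ and $C(\xi,c')$ differ exactly in $\Phi_Y$. For $\beta\in\Phi_Y$ the functor $T_\beta$ becomes the identity after applying $B_J$. All the standard objects with involution $\theta$ used below are of the form $I_{c,v}$ or $I_{c',v}$, so they are free.

*Inert walls.* There is nothing to prove if $\Phi_Y$ is empty. In type $A_1\times A_1$, apply Lemma 6.1(a) once from each side. Both give the same standard object.

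In type $A_2$ the same procedure leads to two positive systems separated by the real root. In one of them the integral complex root $\beta$ is simple, up to sign. Apply Lemma 6.1(b) with this system as $C'$. For each $z''$ the root $\beta$ is imaginary, long and integral. By (2.1a) it is compact for $\widetilde K$, and by (5.1) it has no trivial monodromy for $K_H$. So $S_{z''}B_J=0$ on both sides, and $\phi$ gives $D_c\simeq D_{c'}$.

*Reducing walls.* Lemma 6.1(b) gives maps $\phi,\phi'$ in both directions between $I_{c,j_c}$ and $I_{c',j_{c'}}$. Their cokernels are nonzero and are killed by $a_Y$. The module $I_{c',j_{c'}}$ is not divisible by $a_Y$ inside $I_{c,j_c}$, because the cokernel has no composition factor equal to its head; the same holds with $c$ and $c'$ exchanged. So each map generates the rank one module of $A$-linear maps in its direction.

Now $a_Y\phi^{-1}$ is such a map, so it is a multiple of $\phi'$. Hence $\phi'\phi$ divides $a_Y$. It is not a unit, so it is $a_Y$ up to a unit. By Lemma 3.5(c), neither map becomes divisible by $a_Y$ after applying $B_J$.

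*Even and odd walls.* Here $\Phi_Y$ is integral, and corresponds to a subset $J'\subset J$. By Lemma 3.5(c) it suffices to prove (P5) and (P6) for $I_{c,j_c}B_{J'}$ and $I_{c',j_{c'}}B_{J'}$.

For $\mathcal C$, translate to a weight $\lambda_0$ which is singular exactly on $\Phi_Y$. We obtain deformed principal series for $c$ and $c'$, with a common parameter $(\sigma_0,\lambda_0+t)$, where $\lambda_0|_{\mathfrak a}\in Y$. We use the following results of Knapp and Stein [KS]. The normalized intertwining operator is invertible along $Y$. If the rank one Plancherel factor $\mu_Y$ vanishes at $\lambda_0$, then $r\sigma_0\simeq\sigma_0$ and the resulting involution is scalar along $Y$. If $r\sigma_0\simeq\sigma_0$ and $\mu_Y\neq0$, it is not scalar.

By Harish-Chandra's formula [HC], $\mu_Y$ is a constant times $\prod(\lambda_0+t,\beta)$, over the positive nonimaginary roots vanishing on $Y$. If one of these is a real root $\alpha$, there is the further factor
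$$
\frac{\sin\pi x}{\cos\pi x-(-1)^{\rho_\alpha}\kappa},\qquad x=\langle\lambda_0+t,\alpha^\vee\rangle,\quad\kappa=\tfrac12\sigma_0(\tilde m_\alpha+\tilde m_\alpha^{-1}).
$$
Here $\rho_\alpha$ is the value on $\alpha^\vee$ of half the sum of these roots. If $\alpha$ is metaplectic then $\kappa=0$. Otherwise $\rho_\alpha$ is odd and $\kappa=\varepsilon(\alpha)$. So $\mu_Y(\lambda_0)=0$ exactly when $Y$ is even, which proves (P5) and (P6).

For $\mathcal C^\vee$, let $L\subset H$ be the Levi subgroup with roots $\Phi_Y$, and $K_L$ its preimage in $K_H$. The subgroups $b_{C(\xi,c)}$ and $b_{C(\xi,c')}$ lie in one parabolic subgroup with Levi factor $L$. Both objects are pulled back from the direct image of $\tau$ on the corresponding partial flag variety. This gives (P5).

That direct image factors through $K_H/T_K\to K_H/K_L$. If $Y$ is even, the fiber has the homotopy type of $\mathbb P^1$. So $\tau$ descends, $r\in W'_H$, and the direct image has the form $\mathcal K\otimes_{A^r}A$. Take $\omega=1\otimes r$.

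If $Y$ is odd and $r\in W'_H$, the map is a double cover. The involution $\omega$ is a deck transformation, and its two eigenspaces are different local systems. Evaluating on their intersection cohomology sheaves shows that neither of $1\pm\omega$ is divisible by $a_Y$. ∎

## 7. The Dual Group

**Proposition 7.1.** *There is a dual datum with $W'_H=W'$, and $W'/N_0$ has order at most two.*

**Proof.** On each real simple factor of $H$ take the cover satisfying (2.1). On a factor with no metaplectic roots take the trivial cover instead. Let $\chi$ be the resulting character of the lattice of loops in $T^\vartheta$.

A genuine $\tau$ exists if and only if $\chi=\mathcal L$ on this lattice. The lattice is generated by the $\vartheta$-imaginary coroots and the elements $\beta^\vee+\vartheta\beta^\vee$. The equality follows from (D2) and (2.1a) for the first kind, and from (2.1b) and (2.1c) for the second. By (5.1), the monodromy condition in (D3) is automatic for metaplectic roots. By Proposition 6.2 both $W'$ and $W'_H$ lie between $N_0$ and $N$.

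It remains to construct $\vartheta$, to check (D3) for short roots, and to match the two groups.

*(a) $G$ is simply laced.* Let $\Lambda$ be the root lattice of $\Delta$. Choose any involution $\vartheta_0$ inducing $-\theta$; one exists because every involution of the root system comes from a Cartan subgroup of a quasisplit form. Its character $\chi_0$ extends its grading of the imaginary roots.

By (2.1b) and (2.1c), $\mathcal L\chi_0^{-1}$ is a character of $\Lambda^{\vartheta_0}/(1+\vartheta_0)\Lambda$. So it is given by an element $t\in T_{\rm ad}$ with $t\vartheta_0(t)=1$, that is, by a class in the $\theta$ cohomology of the torus. Then $\vartheta=\operatorname{int}(t)\vartheta_0$ satisfies (D2). There are no odd walls, so $N_0=N$ by Lemma 2.3.

*(b) $G$ is of type $C_n$, $F_4$ or $G_2$.* Here $\theta=-1$. We claim that $\varepsilon$ is multiplicative on sums of roots. For $G_2$ this holds because the coroots satisfy the same relations as the roots modulo $2$.

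Otherwise write $\varepsilon(\alpha)=(-1)^{2(\lambda,\alpha)}\delta(\alpha)$, where $\delta$ is $1$ on long roots and $\sigma(\tilde m_\alpha)$ on short ones. Two short roots in a system of type $B_2$ have the same $\tilde m_\alpha$, namely $-1\in SU(2)$. The cover splits over an $SL(3,\mathbb R)$ generated by short roots. So $\delta$ is multiplicative, which proves the claim.

Let $\vartheta$ be the inner involution with grading $\varepsilon$, and take $K_H$ connected. Then $W'_H=N_0$.

We show $W'=N_0$. This is clear for $G_2$, which has no odd walls. Otherwise, suppose $w\in W'$ preserves the positive even roots. Then $w$ fixes their sum, so it lies in the Weyl group of the integral roots orthogonal to that sum. These roots are all odd, so no sum or difference of two of them is a root. Hence $w=\prod_{\alpha\in\Sigma}s_\alpha$, for a set $\Sigma$ of strongly orthogonal odd short roots.

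If $\alpha(m)=-1$, conjugation by a representative of $s_\alpha$ multiplies $m\in\widetilde M$ by $\tilde m_\alpha$. It follows that $w\sigma\simeq\sigma_w\otimes\sum_\Sigma\alpha$.

Suppose $\Sigma$ is nonempty. In type $C_n$ the group $\widetilde M$ is abelian, and $\sum_\Sigma\alpha$ is a nontrivial character of it, since the roots in $\Sigma$ have disjoint supports. In type $F_4$ the set $\Sigma$ is a single root, and this root is $-1$ on the central element $\tilde m_\beta$ for some short $\beta$. In both cases $w\notin W'$. So $\Sigma$ is empty and $w=1$.

*(c) $G(\mathbb R)=\operatorname{Spin}(q+2k+1,q)$.* In the usual coordinates the short roots $e_i$ are real for $i\le q$, and imaginary for $i>q$. The coordinates with $2\lambda_i\in\mathbb Z$ span a factor $B_m$ of $\Delta$, which contains $\Delta_I$. The other factors consist of long real roots, and are treated as in (a).

For $i\le q$ we have $\tilde m_{e_i}=(-1,1)\in\operatorname{Spin}(q+2k+1)\times\operatorname{Spin}(q)$. So $\varepsilon(e_i)\varepsilon(e_{i'})=\varepsilon(e_i\pm e_{i'})$. If $e_j$ is imaginary then $(-1,1)=\exp(\pi i\,e_j^\vee)$, which gives
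$$
\varepsilon(e_i)=-(-1)^{2\lambda_i+2\lambda_j}.\tag{7.2}
$$

Write the vector representation of the factor $B_m$ of $H$ as an orthogonal sum $E_+\oplus E_-$, as follows. Put the zero weight line in $E_+$. For $e_i$ real, put the plane of weights $\pm e_i$ in $E_{\varepsilon(e_i)}$. For $e_j$ imaginary, put one line of the plane of weights $\pm e_j$ in each summand. The corresponding involution satisfies (D2). Let $K^0=\operatorname{Spin}(E_+)\times\operatorname{Spin}(E_-)$, with $(-1,-1)$ acting by $-1$ in genuine representations.

We check (D3) for the short simple root $e_j\in\Delta_I$. In $K^0$ we have $\tilde m_{e_j}=(-1,1)$. If $m=k$ we are free to choose the sign $\tau(-1,1)$. Otherwise take a real $e_i$ in $B_m$. Then $\exp(\pi i\,e_i^\vee)$ is $(-1,1)$ or $(1,-1)$, according to the sign $\varepsilon(e_i)$. So (5.1) equals $\varepsilon(e_i)(-1)^{2\lambda_i+2\lambda_j}$, which is $-1$ by (7.2).

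If there are no odd roots then $N=N_0$, and we take $K^0$. Otherwise fix an odd root $\alpha$. Then $N=N_0\sqcup N_0s_\alpha$. We show that both values of $W'_H$ occur.

Let $K^+\supset K^0$ be the even part of $\operatorname{Pin}(E_+)\times\operatorname{Pin}(E_-)$, with signs chosen so that it maps to $\operatorname{Spin}(2m+1)$. The reflection $s_\alpha$ is represented by $n=(e_0,f)\in K^+$. Here $e_0$ is the zero weight vector, and $f$ lies in the plane of $\alpha$. This element fixes $\tau$.

If $k=0$, then $s_\alpha$ has no representative in $K^0$. So $K^0$ gives $N_0$ and $K^+$ gives $N$.

If $k>0$, the group $T_K$ for $K^+$ is generated by that for $K^0$ and an element $t$, the product of the two lines in the plane of $e_j$. We have $nt\in K^0$, and the commutator of $n$ and $t$ is $(-1,-1)$. There are two cases.

- If $t$ moves $\tau$, then $K^0$ gives $N_0$. The induced representation of $\tau$ is irreducible and is fixed by $n$, so $K^+$ gives $N$.
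- If $t$ fixes $\tau$, then $K^0$ gives $N$. The two extensions of $\tau$ are exchanged by $n$, so $K^+$ gives $N_0$.

In each case one of the two groups has $W'_H=W'$. ∎

## 8. Proofs of the Main Theorems

**Proof of Theorem 1.1.** Choose $(\sigma,\lambda)$ as in Proposition 4.1, and a dual datum as in Proposition 7.1. By Propositions 4.1, 5.3 and 6.2, both $\mathcal C$ and $\mathcal C^\vee$ are of type $W'$. By Theorem 3.2 they are equivalent as $\mathcal H$-module categories. Pass to modules of finite length, and let $\mathcal M^\vee$ correspond to the summand $\mathcal M$. Theorem 1.2 shows that $\mathcal M^\vee$ is a block. ∎

**Proof of Theorem 1.2.** Identify $\mathcal C$ with $\mathcal C^\vee$. For a parameter $z$ for $C$, on either side, set
$$
\ell(z)=\tfrac12\bigl(\#\{\beta\in C\mid\theta_z\beta\in C\}+\dim V^{\theta_z}\bigr).
$$
Up to a constant this is the dimension of the orbit on the dual side. In Lemma 6.1 the lengths of $z'$ in (a) and of $z''$ in (b) are $\ell(z)+1$, while $\ell(z')=\ell(z)$ in (b).

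We show by induction on $\ell$, for all $C$ at once, that the two sides have the same standard objects, with the same involutions. We also show that the dual ones are concentrated in even degrees. This holds for the $M_c$.

Suppose it holds up to length $\ell(z)$. These objects are then free, so Lemma 6.1 applies on both sides. In case (a) both sides give $S_zT_\beta$.

In case (b) we have two standard objects of length $\ell(z)$, with the same involution, embedded in $S_zT_\beta$ with torsion cokernels. There is a nonzero map between them. Their $\widetilde K$-orbits have the same dimension, so they are the same object $S_{z'}$.

On the side of $\mathcal C$ we have $\operatorname{Hom}(S_{z'},S_{z''})=0$. So the dual embedding is $a\phi$, for some $a\in A_z$. Evaluate the dual sequence on the intersection cohomology sheaf of $z'$. The first term is $A_z$ and the last is zero, so $a$ is a unit. Hence the two cokernels agree, and so do their indecomposable summands. Evenness passes to cokernels. By Lemma 6.1(c) this completes the induction.

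Now let $C$ be a positive system for which $\operatorname{Re}\lambda$ is dominant. We obtain a bijection $z\mapsto z^\vee$ with $S_z=S_{z^\vee}$. Consider the matrix of ranks of $\operatorname{Hom}(P,S_z)$ over $A_z$, as $P$ runs over the indecomposable projectives. It is unitriangular for the labelling of the $P$ by irreducible modules, and also for their labelling by intersection cohomology sheaves. A unitriangular matrix has only one nonzero diagonal of this kind. So the projective cover of $L(y)$ corresponds to $\operatorname{IC}(y^\vee)$.

The rank is $m(z,y)$, because $S_z$ is free. For the same reason it is the multiplicity of $\tau_{z^\vee}$ in the stalks of $\operatorname{IC}(y^\vee)$, and these stalks lie in even degrees. Taking Euler characteristics and shifting into the perverse heart gives the formula. ∎

## 9. Examples

**Example 9.1.** Let $\widetilde G(\mathbb R)=Mp(2,\mathbb R)$ and $\lambda=\rho/2$. Then $W=1$, and there are two chambers, separated by a reducing wall. Each block has two irreducible modules, an even oscillator representation and a discrete series. By (P5) the block is the category of finite dimensional modules over
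$$
\begin{pmatrix}A&A\\ \mathfrak m&A\end{pmatrix},\qquad A=\mathbb C[[t]].
$$
This is the completed Ext algebra of the constant sheaves on $\{0\}\subset\mathbb A^1$, equivariant for $\mathbb G_m$. The dual group is again $Mp(2,\mathbb R)$.

**Example 9.2.** Let $\widetilde G(\mathbb R)$ be the double cover of the split form of $F_4$, and suppose $\Delta$ is the whole root system. If every root is integral then all long roots are even. The dual group then has the Lie algebra of the compact form or of $F_{4(-20)}$, so the block is dual to a block of a linear group. If some root is not integral, the dual group is $\widetilde G(\mathbb R)$ itself.

**Example 9.3.** Let $\widetilde G(\mathbb R)$ be the double cover of $\operatorname{Spin}(5,2)$, with every root integral. By (7.2) both $e_1$ and $e_2$ are odd. The character $e_1$ is nontrivial on the center of $\widetilde M$, so $W'=N_0$.

On the dual side $\dim E_+=2$, $\dim E_-=5$ and $k=1$. For $K^0$ the representation $\tau$ is determined by its differential, so $K^0$ gives $W'_H=N$. Our construction therefore uses the disconnected group $K^+$, although $\widetilde G(\mathbb R)$ is connected.
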